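\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\sbf}{\mathbf{S}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title[Rectifiability and $p$-harmonic measure]{Rectifiability, cones and $p$-harmonic measure in higher codimension}
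\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{31C45, 35J92, 28A75, 42B37}
\keywords{$p$-harmonic measure, uniform rectifiability, higher codimension}

\begin{abstract}
Let $1\le d\le n-2$ and $p>n-d$. We prove that $p$-harmonic measure on any $d$-dimensional uniformly rectifiable set in $\R^n$ is an $A_\infty$ weight with respect to Hausdorff measure $H^d$. In particular, Dahlberg's theorem holds for the $p$-Laplacian on Lipschitz graphs of higher codimension, with no restriction on the Lipschitz constant, and for every $p$ for which the measure exists. For an arbitrary closed set, we show that $H^d$ is absolutely continuous with respect to $p$-harmonic measure on the set of cone points. This applies to rectifiable sets satisfying a weak lower regularity condition, and hence to all continua of finite length. Both results are obtained by approximating the complement of the set from within by unions of cones over Lipschitz graphs. We also show that, in contrast with codimension one, the converse fails: for all such $d$ and $p$ there is a purely unrectifiable Ahlfors-David regular set on which $p$-harmonic measure is comparable to $H^d$.
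\end{abstract}

\maketitle

\section{Introduction}

Absolute continuity of harmonic measure is closely tied to rectifiability of the boundary. The first result of this kind is that of \cite{RR}, for planar Jordan domains. In higher dimensions, harmonic measure is an $A_\infty$ weight with respect to surface measure in Lipschitz domains \cite{Dah} and in chord-arc domains \cite{DJ,Se}. In \cite{ABHM} it was shown that one half of mutual absolute continuity needs no connectivity: on a rectifiable set of codimension one, with locally finite measure and a weak lower regularity property, sets of positive surface measure are charged by harmonic measure. Conversely, absolute continuity forces rectifiability \cite{AHM3TV}. We refer to \cite{To} for a recent survey. For the $p$-Laplacian in codimension one, the $A_\infty$ property was obtained in \cite{LN1,LN2}, and in \cite{HLMN} it was proved that the weak-$A_\infty$ property of $p$-harmonic measure on an Ahlfors-David regular (``ADR'') set implies uniform rectifiability.

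ADR sets of dimension $d\le n-2$ in $\R^n$ are invisible to harmonic functions, and two substitutes for the Laplacian have been studied. The first is the $p$-Laplacian with $p>n-d$, for which Lewis and Nystr\"om \cite{LN3} proved boundary Harnack inequalities near low-dimensional Reifenberg flat sets. The second is the class of degenerate linear operators of David, Feneuil and Mayboroda \cite{DFM1}. For suitable operators in that class, the $A_\infty$ property was proved on Lipschitz graphs with small constant in \cite{DFM2}, and on all uniformly rectifiable sets in \cite{DM,Fe}. Those operators are built from the set, the coefficient being a power of a regularized distance to it. The $p$-Laplacian does not depend on the set, and for it the basic question has to our knowledge remained open, even for Lipschitz graphs with small constant: \emph{are $p$-harmonic measure and $H^d$ mutually absolutely continuous?} The Rellich identity that underlies the theory in codimension one involves the boundary values of $|\nabla u|^p$, and in higher codimension these are infinite even when the set is a plane.

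In this paper we answer the question affirmatively, with $A_\infty$ bounds, on all uniformly rectifiable sets and for all $p>n-d$ (Theorem \ref{T1}). We also obtain a qualitative result on the cone points of an arbitrary closed set (Theorem \ref{T2}). Finally, we show that the theorems of \cite{AHM3TV,HLMN} have no counterpart in this setting (Theorem \ref{T4}).

The scheme of the proofs comes from \cite{ABHM}, and has its origins in McMillan's theorem. There, lower regularity turns approximate tangent planes into cones that miss the set. The union of many parallel cones is a Lipschitz subdomain, and Dahlberg's theorem is transferred from the subdomain to the original set. In higher codimension, the union of the cones is the exterior of a tube around a Lipschitz graph, the radius of the tube being a Lipschitz function which may vanish. No analogue of Dahlberg's theorem was available in such a region, and our main step is to supply one (Theorem \ref{T3}). It is a logarithmic lower bound for \emph{every} positive solution in the region, with no boundary condition. For this reason it applies directly to the original solution, and it can be summed over a corona decomposition. To prove it we compare the solution with a power of a regularized distance. The divergence free Newtonian field used in this comparison is borrowed from the linear theory \cite{DM,Fe}, as is the idea of estimating the logarithm of the quotient \cite{DFM3}. We do not linearize the equation, so we need neither a lower bound for $|\nabla u|$ nor a boundary Harnack inequality.

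The results are stated in Section \ref{S2}. Section \ref{S3} contains definitions and known facts, and Section \ref{S4} the proofs of the positive results. The unrectifiable sets are constructed in Section \ref{S5}.

\section{Main Results}\label{S2}

Throughout the paper $d$ is an integer, and
\[
1\le d\le n-2,\qquad n-d<p<\infty,\qquad \beta:=\frac{p-n+d}{p-1}\in(0,1).
\]
In particular $p>2$. Given an open set $O$ and a closed set $E$ in $\R^n$, we write $u\in\PP(O,E)$ if $u$ is continuous in $O$, vanishes on $E\cap O$, and is positive and $p$-harmonic in $O\setminus E$. The associated $p$-harmonic measure is $\mu=\mu_u=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. We set $\sigma=H^d|_E$ and $\Delta(x,r)=B(x,r)\cap E$. The remaining terminology is explained in Section \ref{S3}.

\begin{theorem}\label{T1}
Let $E\subset\R^n$ be uniformly $d$-rectifiable. There are $q>1$ and $C>1$, depending only on $n,d,p$ and the uniform rectifiability constants, with the following property. Let $x\in E$, $0<r<\diam(E)/C$ and $u\in\PP(B(x,Cr),E)$. Then $\mu_u$ and $\sigma$ are mutually absolutely continuous on $\Delta=\Delta(x,r)$, and $k=d\mu_u/d\sigma$ satisfies
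\begin{equation}\label{eRH}
\Big(\fint_\Delta k^q\,d\sigma\Big)^{1/q}\le C\exp\Big(\fint_\Delta\log k\,d\sigma\Big).
\end{equation}
\end{theorem}

The range of $p$ is optimal, since for $p\le n-d$ sets of locally finite $H^d$-measure have zero $p$-capacity. The next result assumes nothing about the size of $E$.

\begin{theorem}\label{T2}
Let $E\subset\R^n$ be closed and let $u\in\PP(O,E)$. If $S\subset E\cap O$ is a Borel set of $d$-cone points of $E$ and $H^d(S)>0$, then $\mu_u(S)>0$.
\end{theorem}

\begin{corollary}\label{C1}
Let $E$ be closed and $d$-rectifiable, with locally finite $H^d$-measure, and assume that $E$ satisfies the WLADR condition. Then $\sigma\ll\mu_u$ in $O$ for every $u\in\PP(O,E)$.
\end{corollary}

\begin{remark}
Every continuum of finite length satisfies the hypotheses of Corollary \ref{C1} with $d=1$. The range $p>n-1$ then includes the conformally invariant exponent $p=n$. In Theorem \ref{T2} one cannot expect $\mu_u\ll H^d$ on the cone points: consider a subset of a $d$-plane which is ADR of dimension slightly less than $d$.
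\end{remark}

Both theorems rest on the following estimate. We write $X=(x,y)\in\R^d\times\R^{n-d}$ and fix a unit vector $e\in\R^{n-d}$. Given a Lipschitz map $A:\R^d\to\R^{n-d}$, we put
\[
t=t(X):=|y-A(x)|.
\]

\begin{theorem}\label{T3}
Let $x_0\in\R^d$ and $r>0$. Let $A:\R^d\to\R^{n-d}$ and $\rho:\R^d\to(0,r]$ be $M$-Lipschitz, and let $u$ be positive and $p$-harmonic in
\[
W=\{X:\ |x-x_0|<3r,\ \ \rho(x)<t(X)<5r\}.
\]
Set $\theta(x,s)=s^{-\beta}u(x,A(x)+se)$. Then
\begin{equation}\label{eKey}
\int_{|x-x_0|<r}\log^+\frac{\theta(x_0,2r)}{\theta(x,2\rho(x))}\,dx\le C(n,d,p,M)\,r^d.
\end{equation}
\end{theorem}

Our last result shows that the conclusion of Theorem \ref{T1}, even with $q=\infty$, does not imply any rectifiability.

\begin{theorem}\label{T4}
There are a compact, $d$-ADR, purely $d$-unrectifiable set $E\subset\R^n$ and a constant $C$ such that, whenever $x\in E$, $0<r<1$ and $u\in\PP(B(x,Cr),E)$, there is a number $a>0$ with $a\,\sigma\le\mu_u\le Ca\,\sigma$ on $\Delta(x,r)$.
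\end{theorem}

\begin{remark}
Related phenomena are known for linear equations. In \cite{DJJ} there are planar Cantor sets of small dimension whose harmonic measure is comparable to Hausdorff measure. In \cite{DEM} it is shown that the same comparability holds on every $d$-ADR set with $d<n-2$, for one special operator adapted to the set.
\end{remark}

\section{Preliminaries}\label{S3}

Implicit constants may always depend on $n,d,p$.

\begin{definition}[\bf ADR and Uniform Rectifiability]
A closed set $E$ is {\bf $d$-ADR} if $\sigma(\Delta(x,r))\approx r^d$ for $x\in E$ and $0<r<\diam E$. It is {\bf uniformly $d$-rectifiable} if, in addition, there is $L\ge1$ such that each such $\Delta(x,r)$ meets, in a set of measure at least $r^d/L$, the image of a ball of radius $r$ in $\R^d$ under an $L$-Lipschitz map.
\end{definition}

\begin{definition}[\bf Weak Lower ADR, \cite{ABHM}]
A closed set $E$ satisfies the {\bf WLADR} condition if for $\sigma$-a.e.\ $x\in E$ there are $c_x,r_x>0$ such that $\sigma(\Delta(y,r))\ge c_xr^d$ for all $y\in\Delta(x,r_x)$ and $0<r<r_x$.
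\end{definition}

\begin{definition}[\bf Cone Points]
A point $X\in E$ is a {\bf $d$-cone point} if there are a $d$-dimensional subspace $V$ and $M,R>0$ such that
\begin{equation}\label{eCone}
|\pi_{V^\perp}(Y-X)|\le M\,|\pi_V(Y-X)|\qquad\text{for all } Y\in E\cap B(X,R).
\end{equation}
Here $\pi_V$ denotes the orthogonal projection onto $V$.
\end{definition}

A $d$-ADR set carries a system of dyadic cubes \cite{DS1,DS2}. A cube $Q$ of generation $j$ has $\diam Q\approx\ell(Q):=2^{-j}$ and $\sigma(Q)\approx\ell(Q)^d$, and contains a point $x_Q$ with $\dist(x_Q,E\setminus Q)\ge c_1\ell(Q)$. We write $2Q=\{y\in E:\dist(y,Q)\le\diam Q\}$. A \emph{regime} is a family $\sbf$ of subcubes of a cube $Q(\sbf)\in\sbf$ such that, for each $Q\in\sbf$, all cubes between $Q$ and $Q(\sbf)$ belong to $\sbf$, and either all or none of the children of $Q$ belong to $\sbf$.

\begin{theorem}[Corona decomposition, \cite{DS1,DS2}]\label{Tcor}
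Let $E$ be uniformly $d$-rectifiable and $\eps>0$. The dyadic cubes can be partitioned into regimes and a family $\mathcal B$ so that, for every cube $Q_0$,
\[
\sum_{Q\in\mathcal B,\ Q\subset Q_0}\sigma(Q)+\sum_{\sbf:\ Q(\sbf)\subset Q_0}\sigma(Q(\sbf))\le C_\eps\,\sigma(Q_0).
\]
For each regime $\sbf$ there is a rotated $d$-dimensional $\eps$-Lipschitz graph $\Gamma_\sbf$ such that $\dist(y,\Gamma_\sbf)\le\eps\diam Q$ whenever $Q\in\sbf$ and $y\in2Q$.
\end{theorem}

We use freely the comparison principle and the inequalities of Harnack and Caccioppoli, for which see \cite{HKM}. By Harnack's inequality and interior regularity \cite{Tk}, a positive $p$-harmonic function in $B(X,r)$ is $C^1$ and satisfies
\begin{equation}\label{eGrad}
|\nabla\log u(X)|\lesssim 1/r.
\end{equation}
Since $p>2$, for $a,b\in\R^n$ we have
\begin{equation}\label{eMon}
(|b|^{p-2}b-|a|^{p-2}a)\cdot(b-a)\ge\tfrac12(|a|^{p-2}+|b|^{p-2})|b-a|^2\gtrsim|b-a|^p.
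\end{equation}

\begin{definition}[\bf $p$-Harmonic Measure]
Every $u\in\PP(O,E)$ is a weak subsolution in $W^{1,p}_{\rm loc}(O)$ \cite[Chapters 7 and 21]{HKM}. Its {\bf $p$-harmonic measure} is the Radon measure $\mu$ in $O$, carried by $E$, such that
\[
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dX=-\int\varphi\,d\mu,\qquad\varphi\in C_c(O)\cap W^{1,p}(O).
\]
\end{definition}

For a compact subset $K$ of a ball $B$, let $\cp(K,B)$ be the infimum of $\int|\nabla\varphi|^p$ over $\varphi\in C_c^\infty(B)$ with $\varphi\ge1$ on $K$. If $K$ lies in a $d$-ADR set $\Gamma$, then
\begin{equation}\label{eCap}
K\subset\Bb(x,r),\quad H^d(K)\gtrsim r^d\quad\Longrightarrow\quad\cp(K,B(x,2r))\gtrsim r^{n-p}.
\end{equation}
Indeed, bounding $\varphi$ by the Riesz potential of $|\nabla\varphi|$ gives
\[
H^d(K)\lesssim\int|\nabla\varphi|\dist(X,\Gamma)^{d+1-n}\,dX\lesssim r^{d+1-n/p}\|\nabla\varphi\|_p,
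\]
where H\"older's inequality applies because $p>n-d$.

The next two lemmas are variants of standard estimates (cf.\ \cite{KZ,LN3}).

\begin{lemma}\label{L1}
There is $c_0=c_0(n,p)\in(0,1)$ with the following property. Let $u\in\PP(O,E)$ and $\Bb(x,2r)\subset O$, and write $N(\tau)=\max_{\Bb(x,\tau)}u$. Then
\begin{align}
\mu(\Bb(x,r))&\lesssim r^{n-p}N(2r)^{p-1},\label{eUp}\\
\mu(B(x,2r))&\gtrsim N(r)^{p-1}\cp\big(\Bb(x,r)\cap\{u\le c_0N(r)\},\,B(x,2r)\big).\label{eLow}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eUp}, test with a cut-off function and use Caccioppoli's inequality. For \eqref{eLow}, let $h$ be $p$-harmonic in $B=B(x,2r)$ with the boundary values of $u$. Then $h\ge u$, so Harnack's inequality gives $h\ge2c_0N(r)$ on $\Bb(x,r)$ for some $c_0$. The function $\varphi=\min\{h-u,c_0N(r)\}$ is continuous, belongs to $W^{1,p}_0(B)$, and equals $c_0N(r)$ on the compact set in \eqref{eLow}. By \eqref{eMon},
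\[
\int_B|\nabla\varphi|^p\lesssim\int_B(|\nabla h|^{p-2}\nabla h-|\nabla u|^{p-2}\nabla u)\cdot\nabla\varphi=\int_B\varphi\,d\mu\le c_0N(r)\,\mu(B).\qedhere
\]
\end{proof}

\begin{lemma}\label{L2}
Let $E$ be $d$-ADR, $x\in E$, $0<r<\diam E$ and $\Lambda\ge1$. Let $u\in\PP(B(x,Cr),E)$, and set $\Theta(x,r)=r^{-\beta}\max_{\Bb(x,r)}u$. If $Y\in B(x,\Lambda r)$ and $\dist(Y,E)\ge r/\Lambda$, then
\[
\Theta(x,r)\approx r^{-\beta}u(Y),\qquad\mu(B(x,r))\approx\Theta(x,r)^{p-1}\,r^d.
\]
Here $C$ and the implicit constants depend also on $\Lambda$ and the ADR constant.
\end{lemma}

\begin{proof}
Since $d<n-1$, the set $\R^n\setminus E$ satisfies the corkscrew and Harnack chain conditions \cite{DFM1}. Hence $u(Y)\lesssim\max_{\Bb(x,r)}u$, and for some $L>0$ we have $u(X)\lesssim(r/\dist(X,E))^Lu(Y)$ in $B(x,2r)$. The local maximum estimate for subsolutions holds with every positive exponent \cite[Chapter 3]{HKM}. With exponent $s=1/(2L)$ it gives
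\[
\max_{\Bb(x,r)}u\lesssim\Big(\fint_{B(x,2r)}u^s\Big)^{1/s}\lesssim u(Y).
\]
This is the first assertion. It shows that $\Theta$ takes comparable values on nearby balls of comparable radii. The second assertion now follows from Lemma \ref{L1} and \eqref{eCap}, since $n-p+\beta(p-1)=d$.
\end{proof}

\section{Proofs of the main Theorems}\label{S4}

If $P$ is a $d$-plane, then $\dist(\cdot,P)^\beta$ is $p$-harmonic off $P$. We begin with an approximate version of this solution for a Lipschitz graph. Estimate \eqref{eV4} is of the type found in \cite{Do}.

\begin{lemma}[\bf Existence of a Comparison Function]\label{L3}
Let $A:\R^d\to\R^{n-d}$ be $M$-Lipschitz and compactly supported, with graph $\Gamma$. There are a smooth function $v>0$ and a smooth vector field $H$ in $\R^n\setminus\Gamma$, and a function $\gamma\ge0$ on $\R^d\times(0,\infty)$, such that, with constants depending also on $M$,
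\begin{gather}
v\approx t^\beta,\qquad|\nabla\log v|\lesssim t^{-1},\qquad|H|\lesssim t^{d+1-n},\label{eV1}\\
\int_{\R^n}H\cdot\nabla\Phi\,dX=-|\Sph|\int_{\R^d}\Phi(z,A(z))\,dz\qquad\text{for }\Phi\in\operatorname{Lip}_c(\R^n),\label{eV2}\\
\big||\nabla v|^{p-2}\nabla v-H\big|\lesssim\gamma(x,t)\,t^{d+1-n},\qquad t\,|\nabla\log v|\ge\beta-C\gamma(x,t),\label{eV3}\\
\int_{\R^n}\gamma(x,t)^2\,t^{d-n}\,dX\lesssim\|\nabla A\|_{L^2(\R^d)}^2.\label{eV4}
\end{gather}
\end{lemma}

\begin{proof}
Let $\nu$ be the image of Lebesgue measure under $z\mapsto(z,A(z))$, and put $\alpha=\beta(p-1)$. Define
\[
I_s(X)=\int\frac{d\nu(\xi)}{|X-\xi|^s},\qquad H(X)=\int\frac{X-\xi}{|X-\xi|^n}\,d\nu(\xi),\qquad v^{p-1}=\kappa\,\frac{I_{d+1}^{\alpha+2}}{I_{d+2}^{\alpha+1}},
\]
with $\kappa=\kappa(n,d,p)$ to be chosen. Since $|X-(z,A(z))|\approx t+|z-x|$, we have $I_s\approx t^{d-s}$ and $|\nabla I_s|\lesssim t^{d-s-1}$ for $s>d$. Also $|H|\le I_{n-1}$ and $n-1>d$. This gives \eqref{eV1}. Identity \eqref{eV2} follows from Fubini's theorem and $\operatorname{div}(X/|X|^n)=|\Sph|\delta_0$.

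Suppose for a moment that $A$ is replaced by an affine map with graph $P$. Then $\nu=cH^d|_P$ for some $c>0$. With $\delta=\dist(\cdot,P)$ and $\kappa_s=\int_{\R^d}(1+|z|^2)^{-s/2}dz$, we have
\[
I_s=c\kappa_s\delta^{d-s},\qquad H=c\kappa_n\delta^{d+1-n}\nabla\delta,\qquad v^{p-1}=c\kappa'\delta^\alpha,
\]
where $\kappa'=\kappa\kappa_{d+1}^{\alpha+2}\kappa_{d+2}^{-\alpha-1}$. We choose $\kappa$ so that $\kappa'\beta^{p-1}=\kappa_n$. As $\alpha-p+1=d+1-n$, in the affine case we obtain
\begin{equation}\label{eFlat}
|\nabla v|^{p-2}\nabla v=H,\qquad|\nabla\log v|=\beta/\delta\ge\beta/t.
\end{equation}

We return to general $A$. Let $A_t=\phi_t*A$, where $\phi$ is a standard mollifier, and set
\begin{gather*}
D(x,t,h)=A(x+th)-A(x)-t\,\nabla A_t(x)h,\\
\gamma(x,t)=\int_{\R^d}\frac{|D(x,t,h)|}{t}\,\frac{dh}{(1+|h|)^{d+2}}.
\end{gather*}
Fix $X\notin\Gamma$. To prove \eqref{eV3} we may rescale so that $t(X)=1$. Let $L(z)=A(x)+\nabla A_1(x)(z-x)$. Each of the five quantities $I_{d+1}$, $I_{d+2}$, $\nabla I_{d+1}$, $\nabla I_{d+2}$, $H$ has the form $\int K(X-(z,A(z)))\,dz$, where $K$ is smooth off the origin and homogeneous of degree at most $-d-1$. Both $(z,A(z))$ and $(z,L(z))$ are at distance $\approx1+|z-x|$ from $X$, so
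\[
\big|K(X-(z,A(z)))-K(X-(z,L(z)))\big|\lesssim\frac{|A(z)-L(z)|}{(1+|z-x|)^{d+2}}.
\]
Thus replacing $A$ by $L$ changes each of the five quantities at $X$ by $O(\gamma(x,1))$. For both $A$ and $L$ these quantities are bounded, and the first two are bounded below. On that range, $\nabla\log v$ and $|\nabla v|^{p-2}\nabla v-H$ are Lipschitz functions of them. Hence \eqref{eV3} follows from \eqref{eFlat}.

Finally, $D(\cdot,t,h)$ is obtained from $A$ by the Fourier multiplier $e^{it\xi\cdot h}-1-it(\xi\cdot h)\widehat\phi(t\xi)$. Put $s=t|\xi|$ and $m=1+|h|$. The multiplier is $O(s^2m^2)$ if $sm\le1$, and $O(1+sm/(1+s))$ otherwise. By Plancherel's theorem,
\[
\int_0^\infty\!\!\int_{\R^d}|D(x,t,h)|^2\,dx\,\frac{dt}{t^3}\lesssim m^2\log(1+m)\,\|\nabla A\|_2^2.
\]
By the Cauchy-Schwarz inequality, $\gamma^2\lesssim\int t^{-2}|D|^2m^{-d-3}dh$. Therefore $\iint\gamma^2\,dx\,dt/t\lesssim\|\nabla A\|_2^2$. This is \eqref{eV4}, written in polar coordinates for the variable $y-A(x)$.
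\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $x_0=0$, $A(0)=0$, $r=1$ and $\theta(0,2)=1$. Multiplying $A$ by a cut-off function equal to $1$ on $B(0,3)$ does not change $W$, so we may also assume that $A$ is supported in $B(0,4)$ and $\|\nabla A\|_2\lesssim1$. Let $v,H,\gamma$ be given by Lemma \ref{L3}, and set
\[
a=\nabla\log v,\qquad b=\nabla\log u,\qquad f=\log^+(v/u).
\]
We work in
\[
W'=\{X:\ |x|\le2,\ \ 2\rho(x)\le t(X)\le4\}.
\]
There is $c=c(M)>0$ such that
\begin{equation}\label{eBall}
B(X,c\,t(X))\subset W\qquad\text{for }X\in W'.
\end{equation}
By \eqref{eGrad} and \eqref{eV1}, $|a|+|b|+|\nabla f|\lesssim1/t$ on $W'$. Since $n-d\ge2$, the spheres $\{y:|y-A(x)|=t\}$ are connected. We integrate $\nabla f$ along such a sphere, then in the direction $e$, and then along the surface $\{(x,A(x)+2e)\}$. As $f(0,2e)\lesssim1$, this gives
\begin{equation}\label{eF1}
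f\lesssim1+|\log t|\quad\text{on }W'.
\end{equation}
In the same way, for $|x|\le2$ the function $g(x)=f(x,A(x)+2\rho(x)e)$ satisfies
\begin{equation}\label{eF2}
|\nabla g|\lesssim1/\rho,\qquad|f(X)-g(x)|\lesssim1\ \text{ when }\ 2\rho(x)\le t\le3\rho(x).
\end{equation}
Since $v\approx t^\beta$, it suffices to prove that $\int_{|x|<1}g\,dx\lesssim1$.

\begin{claim}\label{Cl1}
On $W'$ we have $\ v^{p-1}|b|^{p-2}b\cdot(b-a)\ge H\cdot(b-a)-C\gamma^2t^{d-n}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{Cl1}]
Note that $v^{p-1}|a|^{p-2}a=|\nabla v|^{p-2}\nabla v$. By \eqref{eMon} and \eqref{eV3}, the left side is at least
\[
H\cdot(b-a)-C\gamma\,t^{d+1-n}|b-a|+\tfrac12v^{p-1}|a|^{p-2}|b-a|^2.
\]
If $\gamma$ is smaller than a suitable constant, then $|a|\ge\beta/(2t)$ by \eqref{eV3}. Hence $v^{p-1}|a|^{p-2}\gtrsim t^{d+2-n}$, and we conclude by Young's inequality. Otherwise $t|b-a|\lesssim1\lesssim\gamma$, and we discard the last term.
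\end{proof}

We now choose Lipschitz cut-off functions with values in $[0,1]$. Let $\zeta(x)$ equal $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Let $\psi(t)$ equal $1$ for $t\le3$ and $0$ for $t\ge4$. Let $\chi=\min\{1,(t/\rho(x)-2)_+\}$. Then $\nabla\chi$ vanishes outside the layer $\{2\rho\le t\le3\rho\}$, and on that layer $\psi=1$ and $|\nabla\chi|\lesssim1/\rho$. The function $\eta=\zeta\psi\chi$ is Lipschitz and supported in $W'$, and
\begin{equation}\label{eCut}
\int t^{d+1-n}\big(|\nabla\eta|+\zeta|\nabla\chi|\big)\,dX\lesssim\int_{|x|\le2}\Big(\int_0^4dt+\int_{2\rho}^{3\rho}\frac{dt}{\rho}\Big)dx\lesssim1.
\end{equation}
Testing the equation for $u$ with $\eta\,\big((v/u)^{p-1}-1\big)_+$, we get
\[
(p-1)\int_{\{u<v\}}\eta\,v^{p-1}|b|^{p-2}b\cdot(b-a)=\int(v^{p-1}-u^{p-1})_+\,|b|^{p-2}b\cdot\nabla\eta.
\]
The right side is $O(1)$ by \eqref{eCut}, because $v^{p-1}|b|^{p-1}\lesssim t^{d+1-n}$. Moreover, $\nabla f=-1_{\{u<v\}}(b-a)$ a.e. Thus Claim \ref{Cl1} and \eqref{eV4} give $-\int\eta\,H\cdot\nabla f\le C$. Applying \eqref{eV2} to $\Phi=\eta f$, which vanishes on $\Gamma$, we obtain
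\[
\int f\,H\cdot\nabla\eta\le C.
\]
Here $\nabla\eta=\chi\nabla(\zeta\psi)+\zeta\nabla\chi$. By \eqref{eF1}, the first term contributes at most $C\int_0^4(1+|\log t|)\,dt$ in absolute value. In the second we may replace $f$ by $g$ with a bounded error, by \eqref{eF2} and \eqref{eCut}. Hence
\[
\int g\,\zeta\,H\cdot\nabla\chi\le C.
\]
Finally, we apply \eqref{eV2} to $\Phi=g\zeta(1-\chi)$:
\[
|\Sph|\int_{\R^d}g\,\zeta\,dx=\int g\,\zeta\,H\cdot\nabla\chi-\int(1-\chi)\,H\cdot\nabla(g\zeta).
\]
The last integrand is supported where $t\le3\rho$. By \eqref{eF1} and \eqref{eF2}, its integral is bounded in absolute value by
\[
C\int_{|x|\le2}\rho\,\big(\rho^{-1}+1+|\log\rho|\big)\,dx\lesssim1.
\]
Therefore $\int g\zeta\,dx\lesssim1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
After increasing $M$ and decreasing $R$, we may take the parameters $V,M,R$ in \eqref{eCone} from a fixed countable set. For fixed parameters, the points satisfying \eqref{eCone} form a closed set. So the set of cone points in $O$ is a countable union of compact sets $K\subset O$, on each of which \eqref{eCone} holds with fixed parameters, and with $\diam K<R/2$. By the density theorem \cite[Theorem 6.9]{M}, it is enough to show that
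\begin{equation}\label{eDens}
\limsup_{s\to0}s^{-d}\mu(B(X,s))>0\qquad\text{for $H^d$-a.e. }X\in K.
\end{equation}

We rotate so that $V=\R^d\times\{0\}$, and let $K'\subset\R^d$ be the projection of $K$. By \eqref{eCone} and Kirszbraun's theorem, $K$ lies on the graph of an $M$-Lipschitz map $A$. Let $Y=(x,y)\in E$ with $\dist(Y,K)<R/2$. Applying \eqref{eCone} at a point of $K$ whose projection is nearest to $x$, we find that
\begin{equation}\label{eTube}
t(Y)\le2M\dist(x,K').
\end{equation}
Let $x_0\in K'$ be a point of density of $K'$. If $r$ is small, then $2M\dist(\cdot,K')\le r/2$ on $B(x_0,3r)$, and the set $\{|x-x_0|<3r,\ t<5r\}$ lies in $O$ and within distance less than $R/2$ of $K$. For $2^{-j}\le r/2$ put
\[
\rho_j=\min\{r,\ 2M\dist(\cdot,K')+2^{-j}\}.
\]
By \eqref{eTube}, the corresponding region $W$ is contained in $O\setminus E$. Theorem \ref{T3} gives
\[
\int_{K'\cap B(x_0,r)}\log^+\frac{\theta(x_0,2r)}{\theta(x,2^{1-j})}\,dx\le Cr^d,
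\]
with $C$ independent of $j$. By Fatou's lemma, $\limsup_{s\to0}\theta(x,s)>0$ for a.e.\ $x\in K'\cap B(x_0,r)$, and hence for a.e.\ $x\in K'$.

Suppose that such an $x$ is also a point of density of $K'$, and let $X=(x,A(x))$. For small $s$ we have $H^d(K\cap\Bb(X,s))\gtrsim s^d$. Since $u=0$ on $K$, \eqref{eLow} and \eqref{eCap} give
\[
\mu(B(X,2s))\gtrsim s^{n-p}\big(s^\beta\theta(x,s)\big)^{p-1}=s^d\,\theta(x,s)^{p-1}.
\]
This proves \eqref{eDens}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We argue as in \cite{ABHM}. At $\sigma$-a.e.\ $X\in E$, the WLADR bound holds and there is an approximate tangent $d$-plane $X+V$ \cite[Theorem 15.19]{M}. Thus the set $G=\{Z:\dist(Z-X,V)>|Z-X|/2\}$ satisfies $\sigma(G\cap B(X,s))=o(s^d)$. Suppose that $Y\in E$ violates the inequality in \eqref{eCone} with $M=1$, and let $s=|Y-X|$. Then $B(Y,s/10)\subset G\cap B(X,2s)$, which contradicts the WLADR bound if $s$ is small. Hence $X$ is a $d$-cone point, and Theorem \ref{T2} applies.
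\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
All balls and cubes considered below lie in a fixed multiple of $B(x,r)$, and $C$ is taken so large that Lemma \ref{L2} applies to them. Write $\Theta(Q)=\Theta(x_Q,\ell(Q))$. We use Theorem \ref{Tcor} with a small $\eps$, depending only on $n,d$ and the ADR constant.

\begin{claim}\label{Cl2}
Let $\sbf$ be a regime, let $T\in\sbf$, and let $\FF\subset\sbf$ be a finite, nonempty family of pairwise disjoint subcubes of $T$. Then
\[
\sum_{P\in\FF}\sigma(P)\log^+\frac{\Theta(T)}{\Theta(P)}\lesssim\sigma(T).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{Cl2}]
Choose coordinates in which $\Gamma_\sbf$ is the graph of $A$, and let $\pi$ be the projection onto $\R^d$. For $Y,Z\in\R^n$ and $Q\in\sbf$ we have
\begin{equation}\label{eGeo}
|Y-Z|\le2|\pi Y-\pi Z|+t(Y)+t(Z),\qquad t\lesssim\eps\,\ell(Q)\ \text{ on }2Q.
\end{equation}
Define a positive $1$-Lipschitz function on $\R^d$ by
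\[
h(x)=\min_{P\in\FF}\big(\dist(x,\pi P)+\ell(P)\big).
\]

We first show that
\begin{equation}\label{eClose}
t(Y)\le C_2\,\eps\,h(\pi Y)\qquad\text{for }Y\in2T.
\end{equation}
Choose $P\in\FF$ and $Z\in P$ with $|\pi Y-\pi Z|+\ell(P)\le2h(\pi Y)$. Let $Q$ be the smallest cube with $P\subset Q\subset T$ and $Y\in2Q$. Then $Q\in\sbf$, and by minimality and \eqref{eGeo},
\[
\ell(Q)\lesssim\ell(P)+|Y-Z|\lesssim h(\pi Y)+\eps\,\ell(Q).
\]
For small $\eps$ we get $\ell(Q)\lesssim h(\pi Y)$, and \eqref{eClose} follows from \eqref{eGeo}.

Let $r_T=c_3\ell(T)$ and $x_0\in\pi T$. If $c_3$ and $\eps$ are small, then by \eqref{eGeo} every point of $E$ in $\{|x-x_0|<3r_T,\ t<5r_T\}$ belongs to $2T$. Since $h\lesssim\ell(T)$ on $B(x_0,3r_T)$, we can fix $c_4\in(0,1)$ so that $c_4h\le r_T$ there. We set $\rho=\min\{r_T,c_4h\}$, and require that $C_2\eps\le c_4$. By \eqref{eClose}, the region $W$ defined by $x_0,r_T,A,\rho$ misses $E$. So \eqref{eKey} holds for these data.

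Next, let $P'\in\FF$ be different from $P\in\FF$, with $\ell(P')\le\ell(P)$. Then $\dist(x_P,P')\ge c_1\ell(P)$, and for small $\eps$, \eqref{eGeo} gives $\dist(\pi x_P,\pi P')\ge c_1\ell(P)/4$. Consequently the balls
\[
D_P=B\big(\pi x_P,\ \min\{c_1/8,c_3/2\}\,\ell(P)\big)\subset\R^d,\qquad P\in\FF,
\]
are pairwise disjoint, and $h\approx\ell(P)$ on $D_P$. Let $x\in D_P\cap B(x_0,r_T)$. The point $(x,A(x)+2\rho(x)e)$ is at distance $\lesssim\ell(P)$ from $x_P$ and, by \eqref{eBall}, at distance $\gtrsim\ell(P)$ from $E$. By Lemma \ref{L2}, $\theta(x,2\rho(x))\approx\Theta(P)$. In the same way, $\theta(x_0,2r_T)\approx\Theta(T)$. Thus \eqref{eKey} yields
\[
\sum_{P\in\FF}|D_P\cap B(x_0,r_T)|\,\log^+\frac{\Theta(T)}{\Theta(P)}\lesssim\ell(T)^d.
\]
A bounded number of balls $B(x_0,r_T)$ with $x_0\in\pi T$ cover all the $D_P$. Since $|D_P|\approx\sigma(P)$, the claim follows.
\end{proof}

Fix a cube $Q_0$. If $Q_0$ belongs to a regime, we keep only the cubes of that regime which lie in $Q_0$, so that $Q_0$ becomes its top cube. Let $Q\subset Q_0$ be a cube of a later generation $j$. The chain of cubes from $Q_0$ down to $Q$ splits into cubes of $\mathcal B$ and maximal runs lying in a single regime. A run in $\sbf$ starts at $Q(\sbf)$. It ends at a cube $P$ which has generation $j$ or has no children in $\sbf$, and for fixed $\sbf$ and $j$ these cubes form a finite disjoint family $\FF_\sbf$. The values of $\Theta$ on a cube and on its parent are comparable. Using the subadditivity of $\log^+$ along each chain, and summing over the cubes $Q\subset Q_0$ of generation $j$, we obtain
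\begin{multline*}
\sum_Q\sigma(Q)\log^+\frac{\Theta(Q_0)}{\Theta(Q)}\lesssim\sum_{Q'\in\mathcal B,\ Q'\subset Q_0}\sigma(Q')\\
+\sum_{\sbf:\ Q(\sbf)\subset Q_0}\Big(\sigma(Q(\sbf))+\sum_{P\in\FF_\sbf}\sigma(P)\log^+\frac{\Theta(Q(\sbf))}{\Theta(P)}\Big).
\end{multline*}
By Claim \ref{Cl2} and Theorem \ref{Tcor}, the right side is $\lesssim\sigma(Q_0)$, uniformly in $j$.

Let $k$ be the density of the part of $\mu$ that is absolutely continuous with respect to $\sigma$. By Lemma \ref{L2}, for $Y\in Q$ we have $\Theta(Q)^{p-1}\approx\mu(B(Y,2^{-j}))/\sigma(B(Y,2^{-j}))$. This quotient tends to $k(Y)$ for $\sigma$-a.e.\ $Y$. We apply Fatou's lemma, and cover a given surface ball $\Delta'$ by a bounded number of cubes $Q_0$ of comparable size. The result is
\begin{equation}\label{eLog}
\fint_{\Delta'}\log^+\Big(\frac{\mu(\Delta')}{\sigma(\Delta')\,k}\Big)\,d\sigma\le C.
\end{equation}
In particular $k>0$ a.e., and by Jensen's inequality,
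\begin{equation}\label{eAinf}
\frac{\mu(\Delta')}{\sigma(\Delta')}\lesssim\exp\Big(\fint_{\Delta'}\log k\,d\sigma\Big)\le\fint_{\Delta'}k\,d\sigma.
\end{equation}
So the absolutely continuous part of $\mu$ carries a fixed proportion of the mass of every $\Delta'$. By the Besicovitch differentiation theorem, the singular part vanishes. Now \eqref{eAinf} is the reverse Jensen form of the $A_\infty$ condition for the weight $k$, which is doubling by Lemma \ref{L2}. As is well known (see \cite[Chapter I]{ST}), it implies a reverse H\"older inequality, and \eqref{eRH} follows.
\end{proof}

\section{Counterexamples}\label{S5}

In this section we prove Theorem \ref{T4}. At each step of the construction, a ball is replaced by many small balls spread evenly along its boundary. Their number is chosen according to the current size of the solution, so that errors do not accumulate.

We shall use two known estimates. Let $w\ge0$ be a continuous supersolution with Riesz measure $\mu=-\operatorname{div}(|\nabla w|^{p-2}\nabla w)$. If $w$ is defined in $B(x,2r)$, and $w\ge1$ on a compact set $K\subset\Bb(x,r)$, then Maz'ya's estimate \cite[Chapter 6]{HKM} states that
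\begin{equation}\label{eMaz}
\inf_{B(x,r)}w\gtrsim\big(r^{p-n}\cp(K,B(x,2r))\big)^{1/(p-1)}.
\end{equation}
If $p\le n$ and $w$ is defined in $B(x,3r)$, then by \cite[Theorem 1.6]{KM},
\begin{equation}\label{eKM}
w(x)\le C\inf_{B(x,r)}w+C\int_0^{2r}\Big(\frac{\mu(B(x,\tau))}{\tau^{n-p}}\Big)^{1/(p-1)}\frac{d\tau}{\tau}.
\end{equation}

Given $0<\lambda\le s/100$, set
\[
\Psi(\tau)=\int_\lambda^\tau r^{-\frac{n-1}{p-1}}\,dr,\qquad R=s^{\frac{n-1}{p-1}}\,\Psi(s).
\]
Then $\Psi(|X|)$ is $p$-harmonic, $\Psi(s/4)\approx\Psi(s)$, and $R\ge s/2$. If $p>n$, then $R\approx s$. Let $\{\xi_i\}$ be a maximal $s$-separated subset of the sphere $\{|X|=1-\lambda\}$, and let $B_i=\Bb(\xi_i,\lambda)\subset\Bb(0,1)$.

\begin{lemma}\label{L4}
Suppose that $R\le1/100$. Let $U\in\PP(B(0,3),\bigcup_iB_i)$, with $U\le1$ on $\partial B(0,2)$.
\begin{enumerate}
\item[(a)] We have $U\lesssim R$ on $\Bb(0,1+2R)$.
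\item[(b)] If also $U\ge c>0$ on $\partial B(0,2)$, then on each sphere $\partial B(\xi_i,2\lambda)$,
\[
U^{p-1}\approx s^{n-1}\lambda^{p-n}.
\]
\end{enumerate}
The constants depend only on $n$ and $p$, and in {\rm(b)} on $c$.
\end{lemma}

\begin{proof}
(a) Let $G(\tau)=\max_{\Bb(0,\tau)}U$. Comparison with a radial solution in $\{1+R<|X|<2\}$ gives
\begin{equation}\label{eRad}
G(1+20R)\le G(1+R)+CR.
\end{equation}
Choose $X_0$ with $|X_0|=1+R$ and $U(X_0)=G(1+R)$, and let $\xi=(1-\lambda)X_0/|X_0|$. There are $\approx(R/s)^{n-1}$ indices with $\xi_i\in B(\xi,8R)$. Let $K$ be the union of the corresponding $B_i$. We claim that
\begin{equation}\label{eThick}
\cp(K,B(\xi,20R))\gtrsim R^{n-p}.
\end{equation}
Let $\varphi$ be admissible for this capacity, and let $\varphi_i$ be its mean on $B(\xi_i,s/4)$. These balls are disjoint. If $\varphi_i\le1/2$, we multiply $\varphi-\varphi_i$ by a cut-off function and use Poincar\'e's inequality to get
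\[
\int_{B(\xi_i,s/4)}|\nabla\varphi|^p\gtrsim\cp(B_i,B(\xi_i,s/4))\approx\Psi(s)^{1-p}=s^{n-1}R^{1-p}.
\]
If this happens for at least half of the indices, then $\int|\nabla\varphi|^p\gtrsim R^{n-p}$. Otherwise, integrating along rays from the origin, we have
\[
sR^{n-1}\lesssim\int_{||X|-1+\lambda|<s/4}|\varphi|\lesssim s\int|\nabla\varphi|,
\]
and H\"older's inequality gives the same bound. This proves \eqref{eThick}. Now \eqref{eMaz}, applied to $w=1-U/G(1+20R)$ with $r=10R$, shows that $G(1+R)\le(1-c')G(1+20R)$ for some $c'>0$. Together with \eqref{eRad}, this gives $G(1+20R)\lesssim R$.

(b) Fix $i$, and let $Y=\xi_i+\frac s4\,\xi_i/|\xi_i|$. By Harnack's inequality on $\partial B(\xi_i,s/4)$ and comparison,
\[
U(X)\approx U(Y)\,\frac{\Psi(|X-\xi_i|)}{\Psi(s)},\qquad\lambda\le|X-\xi_i|\le s/4.
\]
Since $\Psi(2\lambda)^{p-1}\approx\lambda^{p-n}$, it suffices to show that $U(Y)\approx R$. The upper bound is contained in (a). Comparison with a radial solution gives $U(X)\gtrsim|X|-1$ for $1\le|X|\le2$. In particular $U(Y)\gtrsim s$, which finishes the proof when $p>n$.

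Let $p\le n$, and put $N(\tau)=\max_{\Bb(Y,\tau)}U$. Then $\tau\lesssim N(\tau)\lesssim R$ for $\tau\le R$. Radial comparison around any $\xi_l$, followed by \eqref{eUp}, gives
\[
\mu_U(B_l)\lesssim s^{n-1}R^{1-p}\max_{\Bb(\xi_l,s/4)}U^{p-1}.
\]
The ball $B(Y,\tau)$ meets no $B_l$ if $\tau<s/8$, and meets $\lesssim(\tau/s)^{n-1}$ of them otherwise. Hence
\begin{equation}\label{eMass}
\mu_U(B(Y,\tau))\lesssim\tau^{n-p}\big(N(4\tau)\,\tau/R\big)^{p-1},\qquad0<\tau\le R.
\end{equation}
Let $\eps>0$ be small. Since $N(R)\lesssim\eps^{-1}N(\eps R)$, the pigeonhole principle provides $r\in[\eps R,\sqrt\eps R]$ with $N(8r)\le8^3N(r)$. Write $\omega(\tau)=N(\tau)-U(Y)$. Applying \eqref{eKM} to $w=N(3\tau)-U$ and using \eqref{eMass}, we find $\vartheta=\vartheta(n,p)<1$ such that
\[
\omega(\tau)\le\vartheta\,\omega(3\tau)+CN(8\tau)\,\tau/R,\qquad\tau\le r.
\]
Fix $l$ with $\vartheta^l\le c_0/4$, where $c_0$ is the constant of Lemma \ref{L1}. For small $\eps$, iteration gives
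\[
\omega(3^{-l}r)\le(\vartheta^l+C\sqrt\eps)\,N(r)\le\tfrac12c_0N(r).
\]
If we had $N(3^{-l}r)\le c_0N(r)$, then \eqref{eLow} would give $\mu_U(B(Y,2r))\gtrsim r^{n-p}N(r)^{p-1}$. This contradicts \eqref{eMass} once $\eps=\eps(n,p,c)$ is small enough. Therefore
\[
U(Y)=N(3^{-l}r)-\omega(3^{-l}r)\ge\tfrac12c_0N(r)\gtrsim\eps R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We shall fix $C_0=C_0(n,p)$ large, and then $\lambda$ small. We construct decreasing sets $E_j=\bigcup_{z\in Z_j}\Bb(z,\lambda^j)$, starting from $Z_0=\{0\}$, such that the balls $B(z,4\lambda^j)$, $z\in Z_j$, are disjoint and lie in $B(0,4)$. Let $u_j\in\PP(B(0,4),E_j)$ be the solution with boundary value $1$ on $\partial B(0,4)$. Our inductive hypothesis, which is clear for $j=0$, is that
\begin{equation}\label{eInd}
C_0^{-1}\lambda^{j\beta}\le u_j\le C_0\lambda^{j\beta}\qquad\text{on }\partial B(z,2\lambda^j),\quad z\in Z_j.
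\end{equation}

For $z\in Z_j$, let $\theta_z\in[C_0^{-1},C_0]$ be the maximum of $\lambda^{-j\beta}u_j$ on this sphere, and define $s_z$ by
\begin{equation}\label{eChoice}
\theta_z^{p-1}s_z^{n-1}=\lambda^d.
\end{equation}
Let $\{\xi_i\}$ and $R_z$ be associated with $\lambda$ and $s_z$ as above, and let $Z_{j+1}$ consist of all the points $z+\lambda^j\xi_i$. As $\lambda\to0$ we have $s_z/\lambda\to\infty$, because $d<n-1$, and
\[
R_z\le\big(\lambda^\beta/\theta_z+s_z\big)\log(s_z/\lambda)\to0.
\]
Both limits are uniform in $j$ and $z$. So for small $\lambda$ the new balls have the required separation, and Lemma \ref{L4} applies.

Let $D=\max_{E_j}u_{j+1}$. By comparison, $u_j\le u_{j+1}\le u_j+D$. Lemma \ref{L4}(a) then gives $D\lesssim(C_0\lambda^{j\beta}+D)\max_zR_z$. For small $\lambda$ it follows that
\begin{equation}\label{eStep}
0\le u_{j+1}-u_j\le D\le\frac{c_0}{2C_0}\,\lambda^{j\beta}.
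\end{equation}
By \eqref{eStep} and Harnack's inequality, the function
\[
U(X)=\frac{u_{j+1}(z+\lambda^jX)}{2\theta_z\lambda^{j\beta}}
\]
satisfies $c(n,p)\le U\le1$ on $\partial B(0,2)$. Lemma \ref{L4}(b) and \eqref{eChoice} show that, on the spheres of radius $2\lambda^{j+1}$ about the new centers,
\[
u_{j+1}^{p-1}\approx\lambda^{j\beta(p-1)}\,\theta_z^{p-1}s_z^{n-1}\lambda^{p-n}=\lambda^{(j+1)\beta(p-1)}.
\]
The constants here depend only on $n$ and $p$. This determines $C_0$ and closes the induction.

Let $E=\bigcap_jE_j$, and assume as we may that $\lambda^\beta\le1/2$. By \eqref{eStep}, the $u_j$ converge uniformly to some $u_*\in\PP(B(0,4),E)$, and
\[
u_j\le u_*\le u_j+c_0C_0^{-1}\lambda^{j\beta}.
\]
Let $j\ge1$ and $z\in Z_j$. Then $C_0^{-1}\lambda^{j\beta}\le u_*\le2C_0\lambda^{j\beta}$ on $\partial B(z,2\lambda^j)$, while $u_*\le c_0C_0^{-1}\lambda^{j\beta}$ on $\Bb(z,\lambda^j)$. Moreover,
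\begin{equation}\label{eAnn}
E\cap B(z,4\lambda^j)\subset\Bb(z,\lambda^j).
\end{equation}
Using \eqref{eUp} with $r=\lambda^j$ and \eqref{eLow} with $r=2\lambda^j$, we obtain $\mu_{u_*}(\Bb(z,\lambda^j))\approx\lambda^{jd}$. Hence $\mu_{u_*}(B(x,r))\approx r^d$ for all $x\in E$ and $0<r<1$, with constants that now depend on $\lambda$. Thus $E$ is $d$-ADR and $\mu_{u_*}\approx\sigma$.

Now let $x,r,u$ be as in the statement, with $C\ge6/\lambda$. Choose $j$ with $\lambda^{j+1}\le r<\lambda^j$, and $z\in Z_j$ with $x\in\Bb(z,\lambda^j)$. By \eqref{eAnn} and Harnack's inequality, $u$ is comparable to a constant multiple of $u_*$ on $\partial B(z,2\lambda^j)$. By the comparison principle, the same holds in $B(z,2\lambda^j)$. Lemma \ref{L2}, applied to small balls, shows that $\mu_u$ is comparable to a constant multiple of $\sigma$ on $\Delta(x,r)$.

Finally, suppose that $E$ had a $d$-rectifiable subset of positive measure. By \cite[Theorem 15.11]{M}, there would be $x\in E$ and a $d$-plane $P$ through $x$ such that, for all small $\tau$, every point of $P\cap B(x,\tau)$ lies within $\tau/10$ of $E$. Take $\tau=4\lambda^j$, and $z\in Z_j$ with $x\in\Bb(z,\lambda^j)$. There is a point of $P\cap B(x,\tau)$ at distance $5\lambda^j/2$ from $z$. By \eqref{eAnn}, its distance from $E$ is at least $3\lambda^j/2$, a contradiction. Hence $E$ is purely $d$-unrectifiable.
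\end{proof}

\end{document}
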